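\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\epsilon}
\newcommand{\D}{\mathrm{diam}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bS}{\mathbf S}
\newcommand{\bt}{\mathbf t}
\newcommand{\od}{\overline d}

\title{The scaling limit and the diameter of random planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a uniform connected labelled planar graph $G_n$ with $n$ vertices, with distances divided by a constant times $n^{1/4}$, converges to the Brownian sphere in the Gromov--Hausdorff--Prokhorov sense. In particular $\D(G_n)/n^{1/4}$ has a limit law on $(0,\infty)$, where the previous estimate was $\D(G_n)=n^{1/4+o(1)}$. The same holds for 2-connected planar graphs, and with any weight at edges. When the number of edges is prescribed, we obtain the exact order of the diameter.
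\end{abstract}

\maketitle

\section{Introduction}

Distances in a large random planar map are of order $n^{1/4}$, as Chassaing and Schaeffer~\cite{CS} found for quadrangulations. Le Gall~\cite{LG} and Miermont~\cite{Mi13} proved that rescaled quadrangulations converge to a random compact measured metric space $\bS$, the \emph{Brownian sphere}. The same limit has since been obtained for many families, among them uniform maps~\cite{BJM}, regular critical Boltzmann maps~\cite{ABA}, irreducible quadrangulations~\cite{Fl} and 2-connected maps~\cite{St26}.

For planar graphs, which come without an embedding, convergence to $\bS$ is known in the cubic case~\cite{AFL,St22}, where the 3-connected core is dual to a triangulation. For unrestricted planar graphs the local limit is known~\cite{St23}. On distances, the best result we are aware of is that of Chapuy, Fusy, Gim\'enez and Noy~\cite{CFGN}: the diameter lies in $(n^{1/4-\e},n^{1/4+\e})$ with probability at least $1-\exp(-n^{c\e})$. They left open the existence of limit laws in the scale $n^{1/4}$.

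We write $d_G$ for the graph distance of $G$ and $\nu_G$ for the uniform probability measure on its vertices. A random graph has \emph{weight $y$ at edges} if its probability is proportional to $y^{\#\mathrm{edges}}$; the uniform case is $y=1$. Our main results are the following.

\begin{theorem}\label{main}
Let $y>0$, and let $G_n$ be a random connected labelled planar graph with $n$ vertices and weight $y$ at edges. There is a constant $c\in(0,\infty)$ such that
\[
\big(V(G_n),\,c\,n^{-1/4}d_{G_n},\,\nu_{G_n}\big)\longrightarrow\bS
\]
in distribution for the Gromov--Hausdorff--Prokhorov (GHP) topology. In particular $c\,n^{-1/4}\D(G_n)$ converges in distribution to $\D(\bS)$. The same holds, with another constant, for 2-connected planar graphs.
\end{theorem}

\begin{theorem}\label{main2}
Let $1<\mu<3$. For a uniform connected labelled planar graph with $n$ vertices and $\lfloor\mu n\rfloor$ edges, the ratio of the diameter to $n^{1/4}$ is bounded away from $0$ and $\infty$ in probability. More precisely, for a suitable $c>0$ the spaces rescaled by $c\,n^{-1/4}$ form a tight sequence, and every limit law has a bounded density with respect to the law of $\bS$.
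\end{theorem}

Theorem~\ref{main} also gives limit laws for the radius and the profile seen from a uniform vertex, which answers the question in~\cite{CFGN}. The tail estimates of that paper are not superseded; we use them to control the small pieces of our decompositions.

The proof goes as follows. A random planar graph and a suitably weighted random map both consist of a large 3-connected map $T$, of the same kind, with small pieces substituted at its edges. Both metrics are therefore first-passage distances on $T$, for two different laws of edge lengths. The scaling limit of the map is known, so we must show that the two distances are asymptotically proportional. To do so we imitate an arbitrary law of lengths on $T$ by modifying distances locally in the ambient map. We then prove that every local modification multiplies large distances by a constant (Theorem~\ref{local}).

For this last step we follow the plan of Curien and Le Gall~\cite{CLG} for triangulations: use subadditivity in a half-plane model, then compare thin annuli with the half-plane. Leh\'ericy~\cite{Le} carried it out for quadrangulations and uniform maps. Neither paper covers the weighted maps that we need. We obtain a half-plane model by cutting the labelled trees of Ambj\o rn and Budd~\cite{AB} at a given label, which is an analogue of Krikun's skeleton decomposition~\cite{Kr}. The reduction to first-passage percolation on a core appears in~\cite{AFL,St22}, and the comparison of a map with its core in~\cite{AW}. The passage from one law of the size of the core to another is Stufler's common-core transfer method~\cite{St26}.

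\section{Preliminaries}

\subsection{Conventions}
We write $v(G)$ and $e(G)$ for the numbers of vertices and edges, and $R=n^{1/4}$. An event holds \emph{a.a.s.} if its probability tends to $1$, and a sequence is \emph{negligible} if it is $O(n^{-k})$ for every $k$. The letter $C$ denotes positive constants that may change. A series is \emph{of type $3/2$ at $x$} if it has an expansion in powers of $\sqrt{1-X/x}$ whose first non-zero odd term is the cube.

Let $\eta_G$ be the probability measure on $V(G)$ proportional to the degree. For a signed measure $\sigma$ on a finite metric space, $\|\sigma\|$ is the supremum of $\int f\,d\sigma$ over the $1$-Lipschitz functions with $|f|\le1$. This norm controls the Prokhorov distance. About $\bS$ we use that its measure has full support and that it is homeomorphic to the $2$-sphere~\cite{LGP}.

\subsection{First-passage distances}
Let $\omega\ge1$ be a random variable with finite mean. Give the edges of a finite connected graph $T$ independent lengths distributed as $\omega$, and let $d_\omega$ be the resulting distance. Then $\od_\omega=\EE\,d_\omega$ is a metric determined by $T$, and $d_T\le\od_\omega\le\EE[\omega]\,d_T$.

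\begin{lemma}\label{fpp}
\emph{(i)} Suppose that $\omega$ has an exponential tail, $e(T)\le3n$ and $\D(T)\le n^{1/3}$. Then $\max|d_\omega-\od_\omega|\le n^{1/5}$ except with negligible probability, uniformly in $T$.

\emph{(ii)} Let $\omega,\omega'\ge1$ be defined on the same space, with $p=\PP(\omega=\omega'=1)>0$. Then on every graph
\[
\od_\omega\le\big(1+\EE[\omega;\,\omega\ne\omega']/p\big)\,\od_{\omega'}.
\]
\end{lemma}

\begin{proof}
(i) Truncating the lengths at $L=\log^2n$ has a negligible effect on probabilities and means. The event $d_\omega(u,v)\le s$ is certified by at most $s$ edges, and changing one length changes the distance by at most $L$. Talagrand's convex distance inequality~\cite{Ta} gives
\[
\PP(d_\omega(u,v)\le s)\,\PP(d_\omega(u,v)\ge s+h)\le\exp(-h^2/(4L^2s)).
\]
Only $s\le Ln^{1/3}$ matters, so the claim follows by a union bound over pairs.

(ii) We use concavity, as in~\cite{BK}. Let $\omega''=\omega$ if $\omega=\omega'$, and $\omega''=1$ otherwise. Then $\omega''\le\omega'$ and $\EE[\omega\mid\omega'']\le(1+\EE[\omega;\omega\ne\omega']/p)\,\omega''$. The distance is a concave, increasing and homogeneous function of the lengths, so Jensen's inequality concludes.
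\end{proof}

\subsection{Maps}

\subsubsection{Labelled trees and maps}\label{bij}
A \emph{labelled tree} is a rooted plane tree with integer labels $\ell$, equal to $0$ at the root and differing by at most $1$ along edges. A vertex is \emph{solid} if it has a neighbour with a larger label. List the corners cyclically in contour order. The \emph{successor} $s(i)$ of a corner $i$ is the next corner with label $\ell(i)-1$. If there is none, $s(i)$ is an extra vertex $o$ with label $\min\ell-1$. Define a graph on the solid vertices and $o$ by two rules.
\begin{itemize}
\item[(E1)] Each corner $i$ preceded by a corner with a larger label generates an edge from $i$ to $s(i)$.
\item[(E2)] Each tree edge with equal labels at its ends generates an edge from $s(i)$ to $s(j)$, where $i,j$ are the corners reached after following its two sides.
\end{itemize}
This is the underlying graph of the map obtained by applying Schaeffer's construction and then the Ambj\o rn--Budd bijection~\cite{AB}; see~\cite[Section~2]{BJM}. Rule (E1) gives the edges in the simple faces of the intermediate quadrangulation, and (E2) those in its confluent faces. Labelled trees with $m$ edges correspond in this way to rooted maps with $m$ edges and a marked vertex $o$. Labels differ by at most $1$ along the edges of the map, and $d(v,o)=\ell(v)-\ell(o)$.

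\subsubsection{Critical weights}\label{crit}
For $t>0$ put
\[
b=(2t^2+2t+2)^{-1/2},\qquad a=tb,\qquad z=b^3(b+2a),\qquad x=\frac{a^3(a+2b)}z=\frac{t^3(t+2)}{2t+1}.
\]
Thus $2(a^2+ab+b^2)=1$. As $t$ increases, $x$ increases from $0$ to $\infty$ and $z$ decreases from $1/4$ to $0$, both with non-zero derivative.

A map has weight $x^vz^e$. Let $M_n$ be a random rooted map with $n$ vertices, chosen proportionally to its weight. A labelled tree has weight $x$ per solid vertex and $z$ per edge, and its \emph{size} is its number of solid vertices. A \emph{planted} tree is a labelled tree whose root is declared solid.

\begin{lemma}\label{trees}
\emph{(i)} Planted trees have finite total weight. Under the resulting probability law $\bP$, the total size of $k$ independent trees equals $m$ with probability at most $Ckm^{-3/2}$.

\emph{(ii)} The total weight of trees of size $n$ is $\sim Cn^{-3/2}$, and that of rooted maps with $n$ vertices is $\sim Cn^{-5/2}$. The series $\mathcal M(X)=\sum X^vz^e$ of rooted maps is of type $3/2$ at $x$, and $\mathcal M(x)\le xb^2/z$.

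\emph{(iii)} For $i\ge0$ we have $\pi_i:=\bP(\min\ell\le-i)=\dfrac{t+1}{(i+1)(i+t+1)}$.
\end{lemma}

\begin{proof}
Replace $x$ by a variable $X$. Let $P$ and $Q$ be $z$ times the total weights of planted trees and of trees. Decomposing at the root gives $P(1-P-2Q)=zX$ and $(Q-P)(1-P-Q)=z-zX$. Adding these gives $Q=z+Q^2+2PQ$, whose smaller root we call $q(P)$. Hence $P=X\Phi(P)$, with $\Phi(p)=z/(1-p-2q(p))$.

The series $\Phi$ has positive coefficients. We have $q(a^2)=b^2$, $1-2a^2-2b^2=2ab>0$ and $q'(a^2)=b/a$. It follows that $\Phi$ is analytic beyond $a^2$, and that $p/\Phi(p)$ has a critical point at $a^2$ with value $x$. So $P(x)=a^2$, $Q(x)=b^2$, and the size under $\bP$ is distributed as the total progeny of a critical aperiodic Galton--Watson process with finite variance. The Otter--Dwass formula and the local limit theorem give (i). Both $P$ and $Q$ have a square-root singularity at $x$~\cite[Theorem~VI.6]{FS}, and $Q=z\mathcal M'$ by the bijection. This gives (ii).

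For (iii), let $P_i,Q_i$ be the contributions, at $X=x$, of the trees with all labels larger than $-i$. Then $P_0=0$, and for $i\ge1$,
\begin{equation}\label{rec}
P_i(1-P_{i-1}-Q_i-Q_{i+1})=zx,\qquad(Q_i-P_i)(1-P_{i-1}-Q_i)=z-zx.
\end{equation}
This system is solved in~\cite{AB,BFG}. In our case the solution is
\[
P_i=a^2\frac{i(i+t+2)}{(i+1)(i+t+1)},\qquad Q_i=b^2\frac{i(i+2t+1)}{(i+t)(i+t+1)}.
\]
Indeed, with these values the three brackets in~\eqref{rec} are, in order,
\[
b^2t(t+2)\frac{(i+1)(i+t+1)}{i(i+t+2)},\qquad b^2(1-t^2)\frac{i(i+t+1)}{(i+1)(i+t)},\qquad b^2(t+1)^2\frac{(i+1)(i+t)}{i(i+t+1)}.
\]
To identify this solution with the true one, rewrite~\eqref{rec} as $P_i=zx+P_i(P_{i-1}+Q_i+Q_{i+1})$ and $Q_i=z+Q_i(P_{i-1}+Q_i)+P_iQ_{i+1}$. Both solutions tend to $(a^2,b^2)$ from below. If $\delta$ denotes their difference, the supremum $h$ of the numbers $|\delta P_i|/a$ and $|\delta Q_i|/b$ is therefore attained. If $h>0$, subtracting the equations gives $h<2(a^2+ab+b^2)h=h$, a contradiction.
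\end{proof}

\subsection{Planar graphs}\label{graphs}
We use networks and plane networks as defined in~\cite{CFGN}: they have two poles, and become 2-connected when the poles are joined. A \emph{brick} of a graph or map is a 3-connected component, with at least four vertices, in Tutte's decomposition of one of its blocks. We need the following enumerative results.

(A) \cite{BR,BGW} The sum of $x^{v(T)}$ over rooted 3-connected maps with $m$ edges is asymptotic to $C(x)m^{-5/2}w(x)^{-m}$, locally uniformly in $x>0$, with $w$ analytic.

Let $T_m$ be such a map chosen proportionally to $x^{v(T)}$. By (A) and Chernoff's bound there is $\kappa'>0$ such that $|v(T_m)-\kappa'm|\le m^{0.6}$ except with negligible probability. When this inequality holds we call the map \emph{typical}.

(B) \cite{BGW,GN} Fix $y>0$. The exponential series of 2-connected and of connected planar graphs with weight $y$ at edges have coefficients $\sim Cn^{-7/2}x^{-n}$ and $\sim Cn^{-7/2}\rho^{-n}$, for some $x,\rho>0$. The series $D(X)$ of networks, counted by non-pole vertices, is of type $3/2$ at $x$, and $D(x)=w(x)$. The series $C^\bullet(X)$ of pointed connected planar graphs is of type $3/2$ at $\rho$, and $C^\bullet(\rho)=x$.

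From now on $y$ is fixed, $x$ is given by (B), and $t$ is chosen in Section~\ref{crit} to give the same $x$. We write $w=w(x)$, and $B_n$ for the 2-connected analogue of $G_n$.

\section{Scaling limits for families of maps}

\subsection{Maps}
Addario-Berry and Albenque~\cite[Theorem~14]{ABA} proved that a Boltzmann map with regular critical face weights, conditioned to have $n$ vertices and given the uniform measure on them, converges to $\bS$ in the GHP sense after rescaling by a constant times $n^{-1/4}$. We check that this applies to $M_n$.

\begin{proposition}\label{maps}
For some $c>0$, the space $(V(M_n),c\,d_{M_n}/R,\nu_{M_n})$ converges in distribution to $\bS$.
\end{proposition}

\begin{proof}
Put $\zeta=\sqrt{xz}$. By Euler's formula, our weights are proportional to the Boltzmann weights with $\zeta^k/x$ per face of degree $k$. We use the definitions of~\cite{Mi06}. By Lemma~\ref{trees}(ii), pointed rooted maps have finite total weight and infinite mean size, so the face weights are admissible and critical. The two series $f^\bullet(X,Y)$ and $f^\diamond(X,Y)$ of~\cite{Mi06} converge when $\zeta(Y+2\sqrt X)<1$. Otherwise $f^\diamond=(\zeta/x)((1-\zeta Y)^2-4\zeta^2X)^{-1/2}$ diverges. As $f^\diamond$ is finite at the fixed point $(Z^+,Z^\diamond)$, the series $f^\bullet$ is finite in a neighbourhood of that point. This is regularity.
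\end{proof}

We record three consequences. Here $\delta>0$ is fixed.
\begin{itemize}
\item[(S1)] $\D(M_n)/R$ is bounded away from $0$ and $\infty$ in probability, and $O_P(1)$ balls of radius $\delta R$ cover $M_n$.
\item[(S2)] The smallest $\nu_{M_n}$-mass of a ball of radius $\delta R$ is bounded away from $0$ in probability.
\item[(S3)] Consider the vertex sets that separate two vertices, both at distance at least $\delta R$ from the set. Their smallest diameter, divided by $R$, is bounded away from $0$ in probability.
\end{itemize}
For (S3), use Skorokhod's representation. If the diameter were $o(R)$ along a subsequence, the set and the two vertices would converge along a further subsequence to a point $p$ and two points different from $p$. These two points are joined by a path in $\bS\setminus\{p\}$. Approximating it by a path of $M_n$ contradicts the separation.

Give the edges of a graph independent uniform \emph{marks} in $[0,1)$, and let $K\ge1$ be an integer. A \emph{local rule of range $K$} assigns to each pair of distinct vertices a cost $\lambda(u,v)=\lambda(v,u)\in[1,\infty]$, such that:
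\begin{itemize}
\item $\lambda(u,v)\le K$ if $u,v$ are adjacent, and $\lambda(u,v)=\infty$ if $d(u,v)>K$;
\item if $d(u,v)\le K$, the cost is a fixed measurable function of the marked graph induced on the ball $B(u,K)$, pointed at $u$ and $v$ and taken up to isomorphism.
\end{itemize}
Let $d_\lambda(u,v)$ be the least total cost of a chain of vertices from $u$ to $v$. Clearly $d/K\le d_\lambda\le Kd$.

\begin{theorem}\label{local}
For every local rule there is $c>0$ such that, in $M_n$,
\[
\max_{u,v}|d_\lambda(u,v)-c\,d_{M_n}(u,v)|=o_P(R).
\]
\end{theorem}

The proof is postponed to Section~\ref{proof}. We also need to know that vertices and edges are spread in the same way.

\begin{lemma}\label{mass}
There is $\kappa>0$ such that $e(M_n)=\kappa n+o_P(n)$. Moreover $\|\nu_{M_n}-\eta_{M_n}\|\to0$ in probability, for the metric $d_{M_n}/R$.
\end{lemma}

\begin{proof}
For small $\theta$, let $x_\theta$ be the value associated with $ze^\theta$ in Section~\ref{crit}, and write $x_\theta=x\exp(-\kappa\theta+O(\theta^2))$. Rooted maps have bounded total weight for the parameters $(x_\theta,ze^\theta)$, by Lemma~\ref{trees}(ii). In particular $e(M_n)\le n^2$ a.a.s.

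Let $U$ be a vertex set with $k\le n^{0.9}$ edges leaving it and $e(U)$ edges inside it. Deleting the $k$ edges leaves at most $k+1$ maps, which we root arbitrarily. Given the list of these maps, there are $\exp(O(n^{0.9}\log n))$ ways to restore $U$, the deleted edges and the root. Sum over all lists, using the parameters $(x_\theta,ze^\theta)$ for the maps inside $U$ and $(x,z)$ for the others. The probability that some such $U$ has $|e(U)-\kappa|U||>\e n$ is then at most
\[
o(1)+\exp\big(O(n^{0.9}\log n)+C\theta^2n-|\theta|\e n\big).
\]
This tends to $0$ if $\theta\neq0$ is small enough. Taking $U=V(M_n)$ proves the first claim.

Now cover $M_n$ by $O_P(1)$ balls of radius $\delta R$. By the pigeonhole principle, each can be enlarged to a radius at most $2\delta R$ so that only $O_P(n/R)$ edges leave it. Successive differences of these balls partition the vertices into $O_P(1)$ cells of diameter at most $4\delta R$. By the previous paragraph, the two measures of each cell differ by $o_P(1)$. Since $\delta$ is arbitrary, the second claim follows.
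\end{proof}

\subsection{The 3-connected core}
We treat the three models $X_n\in\{M_n,B_n,G_n\}$ together. An object with a distinguished brick $T$ is obtained by substituting \emph{decorations} at the vertices and edges of $T$.
\begin{itemize}
\item For $B_n$, a vertex decoration is a single vertex, of weight $x$. An edge decoration is a network, with weight $x$ per non-pole vertex and $y$ per edge.
\item For $G_n$, a vertex decoration is a pointed connected planar graph, with weight $\rho$ per vertex and $y$ per edge. An edge decoration is a network with a vertex decoration attached at each non-pole vertex.
\item For $M_n$, a vertex decoration is a single vertex, of weight $x$. An edge decoration is a plane network, with a rooted map (possibly a single vertex) inserted in the corner following each of its half-edges. It has weight $x$ per non-pole vertex and $z$ per edge.
\end{itemize}
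Labelled objects carry the usual factorials. Normalizing the weights gives probability laws on decorations. Let $\xi_V$ be the number of vertices of a vertex decoration, $\xi_E$ the number of non-pole vertices of an edge decoration, and $\omega_X$ the distance between its poles.

\begin{lemma}\label{deco}
In each model, the total weights of vertex and edge decorations are $x$ and $w$. Moreover:
\begin{itemize}
\item[(i)] $\xi_E$ takes every value in $\{0,1,\dots\}$ and $\PP(\xi_E>k)\sim Ck^{-3/2}$. Either $\xi_V=1$, or $\xi_V$ has a tail of the same form.
\item[(ii)] $\omega_X$ has an exponential tail, and $\PP(\omega_X=1)>0$.
\item[(iii)] With probability $1-o(1/n)$, every vertex of a decoration is within distance $2n^{1/5}$ of a pole, or of the pointed vertex.
\item[(iv)] A.a.s., $X_n$ has a brick with at least $n^{0.99}$ edges.
\end{itemize}
\end{lemma}

\begin{proof}
For graphs, the total weights are given by (B). The series $D(X)$, $C^\bullet(X)$ and $D(C^\bullet(X))$ are of type $3/2$, which gives (i) by the Tauberian theorem.

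For maps, let $\zeta$ be a variable marking edges. Let $N$ be the series of edge decorations, and $M$ that of rooted maps with at least one edge and weight $x$ at non-root vertices. Let $\mathcal T$ count rooted 3-connected maps, with no weight on the root edge and its ends. Tutte's decompositions~\cite{Tu} (see~\cite[Sections~3.3 and~3.4]{CFGN}) give
\begin{equation}\label{tutte}
u=\zeta(1+M)^2,\qquad M=u(1+x+xN),\qquad N=u+\frac{xN^2}{1+xN}+\frac{N^2}{1+N}+\mathcal T(N).
\end{equation}
So $\zeta=\Psi(N)$, where $\Psi(N)$ is a rational function of $N$ and $\mathcal T(N)$. The radius of convergence of $M$ and $N$ is $z$, since $x_\theta$ is strictly decreasing. Maps and 2-connected maps counted by edges have coefficient exponent $-5/2$ (see~\cite[proof of Lemma~3.7]{CFGN}). Hence $M'(z)$ and $N'(z)$ are finite, and $\Psi'>0$ on $[0,N(z)]$. We have $N(z)\le w$. If the inequality were strict, $N$ would extend analytically beyond $z$, against Pringsheim's theorem. Thus $N(z)=w$.

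Now fix $\zeta=z$ and let the vertex weight $X$ vary. By the first two equations of~\eqref{tutte}, $N$ is an analytic function of $X$ and $\mathcal M(X)$, and its coefficients dominate those of $zM$. By Lemma~\ref{trees}(ii) it is of type $3/2$, which gives (i).

The tail in (ii) is~\cite[Lemma~5.6]{CFGN} for networks. For plane networks it follows from the exponential tail of the root-face degree~\cite[Lemma~3.9]{CFGN}.

For (iii), consider a single network, plane network, connected graph or map under the weights above. Its size exceeds $n^{3/4}$ with probability $O(n^{-9/8})$. Given a smaller size, it has a vertex farther than $n^{1/5}$ from the poles or the root with negligible probability, by~\cite[Theorems~3.6, 3.8, 4.9 and Lemma~4.4]{CFGN}. The number of graphs or maps attached to a network has finite mean, so a union bound concludes.

For (iv), $G_n$ has a.a.s.\ a block with at least $n^{0.999}$ vertices~\cite[Lemma~4.6]{CFGN}, so it suffices to find a brick with $(n-1)^{0.999}$ edges in $B_n$. By~\cite[Lemma~5.2]{CFGN}, the networks with at least $n-1$ edges and no such brick have negligible total weight. The networks obtained by deleting an edge from $B_n$ have total weight of order $n^{-5/2}$, which proves the claim.

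For maps we adapt the proof of that lemma. Restrict $\mathcal T$ to maps with at most $k$ edges, obtaining $\mathcal T_k$ and $\Psi_k$. By (A), $\mathcal T(w)-\mathcal T_k(w)=O(k^{-3/2})$. By dominated convergence, $\mathcal T_k'(p)-\mathcal T'(\min(p,w))\to0$ uniformly on $[0,w(1+1/k)]$. So for large $k$ the function $\Psi_k$ has positive derivative on this interval and reaches $z(1+c/k)$, for some $c>0$. By Pringsheim's theorem, the series of maps with no brick larger than $k$ is bounded at $z(1+c/k)$. Those with $n$ vertices therefore have weight $O((1+c/k)^{-n})$, which is negligible for $k=\lfloor n^{0.99}\rfloor+1$.
\end{proof}

Say that random integers $m_n$ are \emph{spread around $k_n\to\infty$ with density $h$} if the density of $(m_n+U-k_n)/k_n^{2/3}$ tends to $h$ in $L^1$, where $U$ is independent and uniform on $[0,1)$. Let $p_T(n)$ be the probability that independent decorations on $T$ produce $n$ vertices in total.

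\begin{lemma}\label{core}
Up to an error $o(1)$ in total variation, $X_n$ (without its root or labels) can be sampled as follows. Choose $m_n$, spread around $\alpha n$ with a stable density of index $3/2$; here $\alpha>0$ and the density depend on the model. Take $T=T_{m_n}$, called the \emph{core}. Decorate $T$ independently, conditionally on obtaining $n$ vertices.

Moreover, $n^{2/3}p_T(n)$ is bounded away from $0$ in probability.
\end{lemma}

\begin{proof}
For maps, divide the weight of each rooted map by $2e$. This changes the law of $M_n$ by $o(1)$, by Lemma~\ref{mass} and because $e\ge n-1$. In all three models, the objects with $n$ vertices now have total weight of order $n^{-7/2}$. Consider pairs made of such an object and a brick. By Whitney's theorem in the case of graphs, they are enumerated by rooted 3-connected maps $T$, with weight a constant multiple of
\[
e(T)^{-1}x^{v(T)}w^{e(T)}p_T(n).
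\]
We consider only $n^{0.99}\le m=e(T)\le3n$, so atypical $T$ contribute a negligible amount.

For typical $T$, the mean total size is $m/\alpha+O(m^{0.6})$, where $1/\alpha=\kappa'\EE\xi_V+\EE\xi_E$. By Lemma~\ref{deco}(i) and Gnedenko's local limit theorem,
\begin{equation}\label{llt}
p_T(n)=n^{-2/3}\big(\alpha\,g((m-\alpha n)/n^{2/3})+o(1)\big)\qquad\text{for }|m-\alpha n|\le An^{2/3},
\end{equation}
where $A$ is fixed and $g$ is a stable density of index $3/2$, positive everywhere.

Split the decorations into two \emph{halves}, each with half of the vertices and half of the edges. The size of a half takes any given value with probability at most $Cm^{-2/3}$. It deviates from its mean by $h$ with probability at most $Cmh^{-3/2}$, by truncation and Chebyshev's inequality. Hence
\[
p_T(n)\le Cm^{1/3}|m-\alpha n|^{-3/2}\qquad\text{for }|m-\alpha n|\ge n^{2/3}.
\]
Multiply by $m^{-7/2}$ and sum. The range $n^{0.99}\le m\le\alpha n/2$ contributes $O(n^{-3.6})$. The other values of $m$ outside the window of~\eqref{llt} contribute $O(A^{-1/2}n^{-7/2})$.

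Inside the window, \eqref{llt} shows the following.
\begin{equation}\label{half}
\begin{minipage}{0.85\textwidth}
Given $T$, the conditioned law of each half has a density, bounded in terms of $A$ only, with respect to its unconditioned law.
\end{minipage}
\end{equation}
So a.a.s.\ all decorations have at most $n^{3/4}$ vertices, and $T$ is the only brick with at least $n^{0.99}$ edges. Together with Lemma~\ref{deco}(iv), this shows that forgetting the brick is a bijection from the pairs in the window onto the objects, up to sets of relative weight $O(A^{-1/2})+o(1)$. The lemma follows from~\eqref{llt} on letting $A\to\infty$.
\end{proof}

\begin{lemma}\label{approx}
Let $T$ be the core of $X_n$, and use the metric $d_{X_n}/R$ for norms.

\emph{(i)} Every vertex is within $o_P(R)$ of $V(T)$, and $d_{X_n}=\od_{\omega_X}+o_P(R)$ on $V(T)$, uniformly.

\emph{(ii)} Suppose that, for every $\delta>0$, $T$ is covered by $O_P(1)$ balls of $d_T$-radius $\delta R$. Then for a constant $p\in(0,1)$,
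\[
\|\nu_{X_n}-p\,\nu_T-(1-p)\eta_T\|\to0\quad\text{in probability.}
\]
For maps, also $\|\eta_{M_n}-\eta_T\|\to0$ in probability.
\end{lemma}

\begin{proof}
By~\eqref{half} and Lemma~\ref{deco}(ii)--(iii), all decorations have diameter $o_P(R)$. On $V(T)$, the metric $d_{X_n}$ is the first-passage distance whose edge lengths are the distances between poles. A.a.s.\ we have $\D(T)\le n^{1/3}$ by~\cite[Theorem~3.10]{CFGN}, and the conditioning event has probability at least $1/n$. So Lemma~\ref{fpp}(i) applies despite the conditioning. This proves (i).

For (ii), partition $V(T)$ into $O_P(1)$ cells of $d_T$-diameter at most $2\delta R$, chosen as a function of $T$. By (i), their diameters in $X_n$ are at most $C\delta R+o_P(R)$. Assign each edge of $T$ to one of its ends. Apply the law of large numbers in each half, using~\eqref{half}. A cell $U$ with $e_U$ assigned edges receives $|U|\,\EE\xi_V+e_U\EE\xi_E+o_P(n)$ vertices of $X_n$. Letting $\delta\to0$ gives the first claim, with $p=\alpha\kappa'\EE\xi_V$. The second is proved in the same way, since the number of edges of a decoration has finite mean, $N'(z)$ being finite.
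\end{proof}

\subsection{3-connected maps}
In this subsection, $\omega\ge1$ is any random variable with finite mean and $\PP(\omega=1)>0$.

\begin{proposition}\label{prop}
Let $T$ be the core of $M_n$. There is $c_\omega>0$ such that $\od_\omega=c_\omega d_{M_n}+o_P(R)$ uniformly on $V(T)$.
\end{proposition}

\begin{proof}
Fix integers $k,L\ge1$. Call a vertex \emph{fragile} if it belongs to a connected set of at most $k$ vertices that has at most two outside neighbours. A \emph{link} is a path of length at most $k+1$ between two distinct non-fragile vertices, all of whose inner vertices are fragile. If $u,v$ are linked, add modulo $1$ the marks of the edges lying on links between them, and apply the quantile function of $\omega$. This gives a variable $\omega_{uv}$ distributed as $\omega$. Put
\[
\lambda(u,v)=\begin{cases}\min(\omega_{uv},L)&\text{if $u,v$ are linked,}\\ L&\text{if they are adjacent and not linked,}\\ \infty&\text{otherwise.}\end{cases}
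\]
This is a local rule of range $L+2k+1$.

Suppose that $v(T)>k+2$. Any two vertices of $T$ are joined in $M_n$ by three internally disjoint paths, so no vertex of $T$ is fragile. Hence the fragility of the other vertices depends only on their own decoration, and each link stays in one decoration. As $T$ is simple, two decorations share at most one vertex. It follows that $d_\lambda$, restricted to $V(T)$, is a first-passage distance, in which the length $\omega'$ of an edge is a function of its marked decoration.

We have $1\le\omega'\le L\omega_M$, so $\omega'$ has an exponential tail. As in Lemma~\ref{approx}(i), $d_\lambda=\od_{\omega'}+o_P(R)$ on $V(T)$. Theorem~\ref{local} now gives a constant $c_{k,L}>0$ such that
\begin{equation}\label{ckl}
\od_{\omega'}=c_{k,L}\,d_{M_n}+o_P(R)\quad\text{on }V(T).
\end{equation}

If a decoration has at most $k$ non-pole vertices, they are all fragile. Its poles $u,v$ are then linked, and $\omega'=\min(\omega_{uv},L)$. Take $\omega=\omega_{uv}$ in that case, and an independent copy otherwise. Then $\PP(\omega=\omega'=1)\ge\PP(\omega=1)\PP(\xi_E=0)$, and
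\[
\EE[\omega+\omega';\,\omega\ne\omega']\le2\,\EE[\omega;\,\omega>L]+\EE[\omega]\,\PP(\xi_E>k)+L\,\EE[\omega_M;\,\xi_E>k].
\]
The right side tends to $0$ when $k\to\infty$ and then $L\to\infty$. By Lemma~\ref{fpp}(ii), used in both directions, for each $\e>0$ we can choose $k,L$ so that $\od_{\omega'}$ and $\od_\omega$ agree within a factor $1+\e$ on every graph. By (S1) and Lemma~\ref{approx}(i), the $d_{M_n}$-diameter of $V(T)$ is of exact order $R$. So~\eqref{ckl} shows that the constants chosen for $\e$ and $\e'$ agree within a factor $(1+\e)(1+\e')$. They converge as $\e\to0$, and their limit is the required $c_\omega$.
\end{proof}

\begin{theorem}\label{three}
There is $c>0$, depending on $x$ and $\omega$, with the following property. Let $m_n$ be spread around some $k_n\to\infty$ with any density, and give $T=T_{m_n}$ the metric $c\,m_n^{-1/4}\od_\omega$. Then $T$, with the measure $\nu_T$, converges in distribution to $\bS$, and $\|\nu_T-\eta_T\|\to0$ in probability.
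\end{theorem}

\begin{proof}
First let $T$ be the core of $M_n$. Since $d_T\le d_{M_n}$, Lemma~\ref{approx}(ii) applies, by (S1). Combined with Lemma~\ref{mass}, it gives $p\|\nu_T-\eta_T\|\to0$, and then $\|\nu_{M_n}-\nu_T\|\to0$. Both conclusions now follow from Lemma~\ref{approx}(i) and Propositions~\ref{maps} and~\ref{prop}.

We pass to other laws of $m_n$ as in~\cite{St26}. Let $\phi$ be a bounded continuous function on the GHP space. Let $f(m)$ be either $\EE\phi(T_m)-\EE\phi(\bS)$ or $\EE\|\nu_{T_m}-\eta_{T_m}\|$, for the metric in the statement; put $f(m)=0$ when $T_m$ is undefined. Set $f_n(s)=f(\lfloor k_n+sk_n^{2/3}\rfloor)$. These functions are uniformly bounded.

Let $\alpha$ and $h$ be the constant and the density of Lemma~\ref{core} for maps. Fix $\sigma\in\mathbb R$, and apply the first paragraph to the map with $\lfloor(k_n+\sigma k_n^{2/3})/\alpha\rfloor$ vertices. We get
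\[
\int f_n(s)\,h(s-\sigma)\,ds\longrightarrow0.
\]
The Fourier transform of a stable density has no zero, so by Wiener's theorem the translates of $h$ span a dense subspace of $L^1$. Hence $\int f_n\tilde h\to0$ for every $\tilde h\in L^1$, and so $\EE f(m_n)\to0$.
\end{proof}

\section{Scaling limits for families of graphs}

\subsection{2-connected and connected planar graphs}
We now prove Theorem~\ref{main}. Let $X_n$ be $B_n$ or $G_n$, and let $T$ be its core. By Lemmas~\ref{deco}(ii) and~\ref{core}, Theorem~\ref{three} applies to $T$ with $\omega=\omega_X$, and $e(T)/n\to\alpha$. So $(V(T),c\,\od_{\omega_X}/R,\nu_T)$ converges to $\bS$ for some $c>0$, and $\|\nu_T-\eta_T\|\to0$.

Since $d_T\le\od_{\omega_X}$, the hypothesis of Lemma~\ref{approx}(ii) holds. That lemma shows that $V(T)$ is $o_P(R)$-dense in $X_n$, that $d_{X_n}=\od_{\omega_X}+o_P(R)$ on $V(T)$, and that $\|\nu_{X_n}-\nu_T\|\to0$. The GHP distance between the two rescaled spaces therefore tends to $0$ in probability. Finally, the diameter is a continuous function for this topology. \qed

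\subsection{Planar graphs with a given number of edges}
We deduce Theorem~\ref{main2}. By~\cite{GN}, we can choose $y$ so that $\PP(e(G_n)=\lfloor\mu n\rfloor)=\Theta(n^{-1/2})$. Conditionally on this event, $G_n$ is uniform.

A \emph{spot} is a set $\{u,u',u''\}$ joined to the rest of the graph by a single edge, at $u$, and such that $u$ is adjacent to $u'$ and $u''$. For $n\ge7$, distinct spots are disjoint. Let $G_n^\circ$ be obtained by deleting the edge $u'u''$, if present, in every spot. This changes distances by at most $1$ and preserves the set of spots. Given $G_n^\circ$, with $k$ spots, the number of deleted edges is binomial with parameters $k$ and $y/(1+y)$.

We bound $k$ from below by the counting argument of~\cite{MSW}. Let $j=\lceil\delta n\rceil$, and let $g_n$ be the total weight of connected planar graphs with $n$ vertices. Take a graph with fewer than $j$ spots, attach new spots without the edge $u'u''$ at $j$ distinct vertices, and relabel. The result has at most $2j$ spots, so it arises in at most $4^j$ ways. Hence
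\[
\PP(k<j)\,g_n\binom nj\frac{(n+3j)!}{n!}\Big(\frac{y^3}2\Big)^j\le4^jg_{n+3j}.
\]
By (B), $\PP(k<j)\le C(16\delta/(y\rho)^3)^j$, which is exponentially small for small $\delta$.

When $k\ge j$, the binomial variable takes each value with probability $O(n^{-1/2})$. So for every set $\mathcal E$ of graphs,
\[
\PP\big(G_n^\circ\in\mathcal E\mid e(G_n)=\lfloor\mu n\rfloor\big)\le C\,\PP(G_n^\circ\in\mathcal E)+o(1),
\]
uniformly in $\mathcal E$. By Theorem~\ref{main}, the conditioned spaces are tight, and each limit law is at most $C$ times the law of $\bS$. The claim on the diameter follows, as $0<\D(\bS)<\infty$ almost surely. \qed

\section{Proof of Theorem~\ref{local}}\label{proof}

Fix a local rule of range $K$. We define the constant $c$ in an infinite forest, transfer the estimates to thin annuli of a finite map, and then condition on the size. Each edge of the map is generated by a corner or by a tree edge, where we store its mark. Trees are always understood to carry these marks.

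\subsection{Cutting a tree at a given label}
A planted tree with $m$ edges has a linear sequence of $2m+1$ corners, starting and ending at the root. Let $F$ be a two-sided infinite or a cyclic sequence of planted trees. Concatenate their corners, and apply (E1) and (E2), with (E1) also applied to the first corner of each tree. This defines a graph $\Gamma(F)$ on the solid vertices, with the extra vertex $o$ in the cyclic case. Let $\gamma_k(j)$ be the vertex at the first corner with label $-j$, reading from the start of the $k$th tree. Then $\gamma_k(0),\gamma_k(1),\dots$ is a path of $\Gamma(F)$.

In a tree or a forest, an \emph{$r$-root} is a vertex with label $-r$ whose strict ancestors all have larger labels. Let $\partial_r$ be the set of $r$-roots, and $Z_r=|\partial_r|$. The subtrees at the $r$-roots, with labels shifted by $r$, form the \emph{$r$-forest}. The \emph{$r$-top} is what remains when each of them is reduced to its root, the marks of these subtrees being erased. Note that $\gamma_k(j)$ is a $j$-root. We use two facts, for $r\ge1$ and $Z_r>0$.

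(F1) \emph{Under $\bP$, given the $r$-top, the trees of the $r$-forest are independent with law $\bP$.} Indeed an $r$-root is solid because of its parent, and its subtree does not affect the solidity of any other vertex. So the weight factorizes.

(F2) \emph{The edges generated in the $r$-forest form the graph $\Gamma$ of that forest. The other edges have both ends in the $r$-top and are determined by it.} To see this, note that corners outside the $r$-forest have labels larger than $-r$. The successor of such a corner is outside the $r$-forest or is the first corner of one of its trees. A corner inside the $r$-forest has its successor in its own tree if its label exceeds $-r$. Otherwise the search for its successor skips all outside corners.

In particular, $\partial_r$ separates the rest of the $r$-top from the rest of the $r$-forest and $o$.

By (F1), under $\bP$ the sequence $(Z_r)$ is a Galton--Watson process with $\bP(Z_r>0)=\pi_r\le Cr^{-2}$. It dies out, so $\bE Z_r\le1$. Moreover $\bE[1-(1-\pi_i)^{Z_r}]=\pi_{r+i}$. The quantity $Z-(1-(1-\pi_i)^Z)/\pi_i$ is non-negative, and is at least $Z/2$ when $Z\ge2/\pi_i$. Therefore $\bE[Z_r;Z_r\ge2/\pi_i]\le2(1-\pi_{r+i}/\pi_i)$. Taking $i$ to be a large multiple of $H$, Lemma~\ref{trees}(iii) gives, for every fixed $B$,
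\begin{equation}\label{ui}
\lim_{A\to\infty}\ \limsup_{H\to\infty}\ \max_{r\le BH}\ \bE[Z_r;\,Z_r>AH^2]=0.
\end{equation}

On $\Gamma(F)$ we define a distance $d^*$ by allowing two kinds of steps. One may follow an edge, at cost $K$. One may also jump from $u$ to $v$ at cost $\lambda(u,v)$, provided both are at distance more than $K$ from the roots of $F$. Again $d/K\le d^*\le Kd$. By (F2), a jump allowed in the graph of an $r$-forest is allowed in the whole graph, at the same cost. So the distance $d^*$ of an $r$-forest is an upper bound for the distance $d^*$, or $d_\lambda$, of the whole graph.

\subsection{An infinite forest}
Let $F=(\bt_k)_{k\in\mathbb Z}$ consist of independent trees with law $\bP$. Arbitrarily low labels occur in both directions, so $\Gamma(F)$ is well defined and locally finite.

\begin{lemma}\label{flat}
There is $c\in[1/K,K]$ such that, for fixed $A,\e>0$, the following holds with probability tending to $1$ as $H\to\infty$. For every $0\le k\le AH^2$, and every $H$-root $v$ in a tree $\bt_{k'}$ with $0\le k'\le AH^2$,
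\[
d^*(\gamma_k(0),\gamma_k(H))\le(c+\e)H,\qquad d^*(\gamma_k(0),v)\ge(c-\e)H.
\]
\end{lemma}

\begin{proof}
Let $\theta F$ be the $1$-forest, indexed so that $\gamma_0(1)$ is the root of tree $0$. By (F1), it has the law of $F$ and is independent of the $1$-top. The $1$-tops of $F,\theta F,\theta^2F,\dots$ are thus independent and identically distributed. They determine $F$, so $\theta$ is ergodic. The variables $W_j=d^*(\gamma_0(0),\gamma_0(j))$ satisfy $j/K\le W_j\le Kj$ and $W_{i+j}\le W_i+W_j\circ\theta^i$. By Kingman's theorem, $W_j/j$ converges almost surely to a constant $c$.

We claim that, for fixed $A$ and a fixed integer $B\ge1$,
\begin{equation}\label{unif}
\max_{0\le k\le AH^2}|d^*(\gamma_k(0),\gamma_k(BH))-cBH|=o_P(H).
\end{equation}
Fix $\beta,\delta\in(0,1)$. Call a tree \emph{deep} if it has a label at most $-h$, where $h=\lceil\beta H\rceil$. Cut the indices into blocks of length $\lceil\delta H^2\rceil$. The probability that some block meeting $[0,AH^2]$ contains two deep trees is $O((A+1)\delta/\beta^4)$. Suppose that none does. Then each $k$ is separated by no deep tree from an index $\bar k$, which starts either its block or the next one. So $\gamma_k(j)=\gamma_{\bar k}(j)$ for $j\ge h$, and $d^*(\gamma_k(0),\gamma_{\bar k}(0))\le2Kh$. There are boundedly many indices $\bar k$, and by translation invariance each satisfies the law of large numbers above. Letting $\delta\to0$ and then $\beta\to0$ proves~\eqref{unif}. The case $B=1$ is the upper bound of the lemma.

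For the lower bound, let $N=\lfloor AH^2\rfloor+1$. The number of $H$-roots in $\bt_0,\dots,\bt_{N-1}$ has mean at most $N$, so it is $O_P(H^2)$. These vertices are the roots of the trees $0,1,\dots$ of $\theta^HF$. With probability $1-O(A/B^2)$, none of $\bt_0,\dots,\bt_{N-1}$ has a label at most $-BH$. In that case $\gamma_k$, and the analogous path of $\theta^HF$ started at $v$, both pass through $v'=\gamma_N(BH)$. Applying~\eqref{unif} to $F$ and to $\theta^HF$ gives, uniformly in $k$ and $v$,
\[
cBH-o_P(H)\le d^*(\gamma_k(0),v')\le d^*(\gamma_k(0),v)+c(B-1)H+o_P(H).
\]
Since $B$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Thin annuli}
Consider a finite tree and its map $M$. Let $M^r\subset M$ be the graph of the cyclic $r$-forest, with its distance $d^*$ and its paths $\gamma_k$. Fix $\e\in(0,c)$. For $H>3K$, put
\[
\varrho=(K^2+1)H,\qquad L=10\varrho+1.
\]
Call $u=\gamma_k(0)\in\partial_r$ \emph{good} if
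\[
d^*(u,\gamma_k(H))\le(c+\e)H\qquad\text{and}\qquad d^*(u,\partial_{r+H})\ge(c-\e)H.
\]
Only chains of cost at most $KH$ matter here, so goodness depends only on the ball of radius $\varrho$ around $u$ in $M^r$.

Let $\mathcal B_r$ be the event that $Z_{r+L}>0$, that $\partial_r$ has diameter more than $10\varrho$ in $M$, and that some $r$-root is not good. A path of length less than $L$ from $\partial_r$ cannot reach $\partial_{r+L}$. So by (F2), the event $\mathcal B_r$ is determined by the $(r+L)$-top.

\begin{lemma}\label{annulus}
For fixed $0<\delta<B$, we have $\bE[Z_{r+L};\mathcal B_r]\to0$ as $H\to\infty$, uniformly over $\delta H\le r\le BH$.
\end{lemma}

\begin{proof}
Fix $A$, and condition on an $r$-top with $1\le Z_r=N\le AH^2$. We first show that $\mathcal B_r$ has conditional probability $o(1)$, uniformly.

Cut the cycle of $N$ trees into at most $A/\beta+1$ arcs of at most $\lceil\beta H^2\rceil$ trees. Except with probability $O((A+1)\beta)$, no arc contains two trees with a shifted label at most $-H$. As in Lemma~\ref{flat}, every $r$-root is then within distance $2H$ of $\gamma_k(0)$, for some index $k$ starting an arc.

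For each such $k$, read the $N$ trees starting from $k$, and call them the \emph{window}. Add independent trees on both sides to form an infinite forest $F_k$, with the window at positions $0,\dots,N-1$. With probability $1-o(1)$, all these forests satisfy Lemma~\ref{flat}.

Assume these events, and also that $Z_{r+L}>0$ and $\D(\partial_r)>10\varrho$. Let $u\in\partial_r$. Some $r$-root is at distance more than $5\varrho$ from $u$. Hence some index $k$ starting an arc has $d_M(u,\gamma_k(0))>5\varrho-2H\ge2\varrho$. The ball of radius $\varrho$ around $u$ avoids $\gamma_k(j)$ for $j\le\varrho$ by the triangle inequality. It avoids $o$ and the rest of $\gamma_k$ because of their labels.

Compare $M^r$ with $\Gamma(F_k)$. A corner of the window has the same successor in both, unless the search passes the end of the window; in that case its successor in $M^r$ is on $\gamma_k$ or is $o$. A corner outside the window has its successor outside the window or on $\gamma_k$. So the ball of radius $\varrho$ around $u$ is the same in the two graphs, and $u$ is good by Lemma~\ref{flat}. Letting $\beta\to0$ proves the claim.

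Since $\bE[Z_{r+L}\mid Z_r]\le Z_r$, we obtain
\[
\bE[Z_{r+L};\mathcal B_r]\le\bE[Z_r;Z_r>AH^2]+\bE[Z_{r+L};Z_{r+L}>AH^2]+AH^2\pi_r\cdot o(1).
\]
Now $H^2\pi_r$ is bounded, and we conclude by~\eqref{ui}.
\end{proof}

\subsection{Maps with $n$ vertices}
Let $o$ be a uniform vertex of $M_n$. The pair $(M_n,o)$ is coded by a tree of size $n-1$ chosen proportionally to its weight. Call its law $\PP_n$ and its root vertex $u_0$. On trees with a solid root, $\PP_n\le Cn^{3/2}\bP$ by Lemma~\ref{trees}(ii).

Let $Y_j$ be the total size of the $j$-forest. Given the $j$-top, the size of the tree determines $Y_j$. So by (F1) and Lemma~\ref{trees}(i), every event $\mathcal E$ determined by the $j$-top satisfies
\begin{equation}\label{ac}
\PP_n(u_0\text{ solid},\ \mathcal E,\ Y_j\ge\delta'n)\le C\delta'^{-3/2}\,\bE[Z_j;\mathcal E].
\end{equation}

Fix $\delta>0$ and put $H=\lfloor\beta R\rfloor$. By (S1)--(S3), we can choose $A$ large and $\delta',\beta$ small so that $L\le\delta R$, and so that the following hold with probability at least $1-\e$ for large $n$:
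\begin{itemize}
\item $\D(M_n)\le AR$;
\item every ball of radius $\delta R$ has more than $\delta'n+1$ vertices;
\item every set separating two vertices at distance at least $\delta R$ from it has diameter more than $10\varrho$.
\end{itemize}
Assume these properties, and that $u_0$ is solid. Put $\Delta=d(u_0,o)$. Call $r$ \emph{relevant} if it is a multiple of $H$ with $\delta R\le r\le\Delta-2\delta R$.

For relevant $r$, the set $\partial_r$ separates $u_0$ from $o$ and is at distance at least $\delta R$ from both, so its diameter exceeds $10\varrho$. The $(r+L)$-forest contains every vertex other than $o$ within distance $\delta R$ of $o$, so $Y_{r+L}\ge\delta'n$. There are boundedly many possible values of $r$. By~\eqref{ac} and Lemma~\ref{annulus}, outside an event of probability $o(1)$, all $r$-roots are good for all relevant $r$. We now bound $d_\lambda(u_0,o)$ on both sides.

\emph{Upper bound.} The solid vertex $u_0$ is adjacent to a $1$-root, by (E1). Following successors from there gives a geodesic to $o$ that visits each $\partial_r$. Between levels $r$ and $r+H$, with $r$ relevant, we can replace it by a chain of cost at most $(c+\e)H$. The remaining edges number $O(\delta R)$. So $d_\lambda(u_0,o)\le(c+\e)\Delta+O(K\delta R)$.

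\emph{Lower bound.} Let $u_0,u_1,\dots,u_p=o$ be an optimal chain. Its steps have graph length at most $K$. Let $\tau_r$ be the last index $i$ with $d(u_i,\partial_r)\le K$, which exists because $\partial_r$ separates $u_0$ from $o$. After $\tau_r$, the chain lies in $M^r$ and all its steps are allowed for $d^*$.

The vertex $u_{\tau_r+1}$ is within $2K$ of $\partial_r$, and $H>3K$. So $\partial_{r+H}$ separates this vertex from $o$, and $\tau_{r+H}>\tau_r$. By goodness, the part of the chain from index $\tau_r+1$ to index $\tau_{r+H}$ costs at least $(c-\e)H-3K^2$. These parts are disjoint for distinct relevant $r$. So $d_\lambda(u_0,o)\ge(c-\e)\Delta-O(K\delta R)$.

Since $\Delta=O_P(R)$ and $\e,\delta$ are arbitrary, we have shown that for every $\e>0$,
\[
\PP_n\big(u_0\text{ solid},\ |d_\lambda(u_0,o)-c\,d(u_0,o)|>\e R\big)\longrightarrow0.
\]

The law $\PP_n$ is invariant under re-rooting at a uniform corner, and this does not change the marked graph or $o$. Each vertex of $M_n$ other than $o$ is solid and has at least one of the $2e(M_n)=O_P(n)$ corners. As $o$ is uniform, only $o_P(n^2)$ pairs $(u,v)$ satisfy $|d_\lambda(u,v)-c\,d(u,v)|>\e R$. By (S2), a.a.s.\ every pair of vertices is within distance $\e R$, coordinatewise, of a pair that does not. Since $d_\lambda\le Kd$ and $c\le K$, we conclude that a.a.s.\ $\max|d_\lambda-c\,d|\le(1+4K)\e R$. This proves Theorem~\ref{local}. \qed

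\section{Concluding remarks}
The constant in Theorem~\ref{main} comes from the subadditive ergodic theorem, and we do not know its value. Two related statements are not proved here. In Theorem~\ref{main2} we expect the limit to be $\bS$ itself; this would require showing that the shape of $G_n$ is asymptotically independent of the Gaussian fluctuation of its number of edges. For 3-connected planar graphs, Theorem~\ref{three} with $\omega=1$ gives convergence to $\bS$ when the number $m$ of edges is averaged over a window of order $m^{2/3}$, but not for each individual $m$.

\begin{thebibliography}{99}
\bibitem{ABA} L. Addario-Berry, M. Albenque, Convergence of non-bipartite maps via symmetrization of labeled trees, \emph{Ann. H. Lebesgue} 4 (2021). Numbering as in arXiv:1904.04786.
\bibitem{AW} L. Addario-Berry, Y. Wen, Joint convergence of random quadrangulations and their cores, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 53 (2017).
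\bibitem{AFL} M. Albenque, \'E. Fusy, T. Leh\'ericy, Random cubic planar graphs converge to the Brownian sphere, \emph{Electron. J. Probab.} 28 (2023).
\bibitem{AB} J. Ambj\o rn, T. Budd, Trees and spatial topology change in causal dynamical triangulations, \emph{J. Phys. A} 46 (2013).
\bibitem{BGW} E. Bender, Z. Gao, N. Wormald, The number of labeled 2-connected planar graphs, \emph{Electron. J. Combin.} 9 (2002).
\bibitem{BR} E. Bender, L. B. Richmond, The asymptotic enumeration of rooted convex polyhedra, \emph{J. Combin. Theory Ser. B} 36 (1984).
\bibitem{BK} J. van den Berg, H. Kesten, Inequalities for the time constant in first-passage percolation, \emph{Ann. Appl. Probab.} 3 (1993).
\bibitem{BJM} J. Bettinelli, E. Jacob, G. Miermont, The scaling limit of uniform random plane maps, via the Ambj\o rn--Budd bijection, \emph{Electron. J. Probab.} 19 (2014).
\bibitem{BFG} J. Bouttier, \'E. Fusy, E. Guitter, On the two-point function of general planar maps and hypermaps, \emph{Ann. Inst. H. Poincar\'e D} 1 (2014).
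\bibitem{CFGN} G. Chapuy, \'E. Fusy, O. Gim\'enez, M. Noy, On the diameter of random planar graphs, \emph{Combin. Probab. Comput.} 24 (2015). Numbering as in arXiv:1203.3079.
\bibitem{CS} P. Chassaing, G. Schaeffer, Random planar lattices and integrated superBrownian excursion, \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{CLG} N. Curien, J.-F. Le Gall, First-passage percolation and local modifications of distances in random triangulations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
\bibitem{FS} P. Flajolet, R. Sedgewick, \emph{Analytic Combinatorics}, Cambridge University Press, 2009.
\bibitem{Fl} W. Fleurat, A Tauberian approach to metric scaling limits of random discrete structures, preprint (2025).
\bibitem{GN} O. Gim\'enez, M. Noy, Asymptotic enumeration and limit laws of planar graphs, \emph{J. Amer. Math. Soc.} 22 (2009).
\bibitem{Kr} M. Krikun, Local structure of random quadrangulations, arXiv:math/0512304.
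\bibitem{LG} J.-F. Le Gall, Uniqueness and universality of the Brownian map, \emph{Ann. Probab.} 41 (2013).
\bibitem{LGP} J.-F. Le Gall, F. Paulin, Scaling limits of bipartite planar maps are homeomorphic to the 2-sphere, \emph{Geom. Funct. Anal.} 18 (2008).
\bibitem{Le} T. Leh\'ericy, First-passage percolation in random planar maps and Tutte's bijection, arXiv:1906.10079.
\bibitem{MSW} C. McDiarmid, A. Steger, D. Welsh, Random planar graphs, \emph{J. Combin. Theory Ser. B} 93 (2005).
\bibitem{Mi06} G. Miermont, An invariance principle for random planar maps, \emph{Discrete Math. Theor. Comput. Sci. Proc.} AG (2006).
\bibitem{Mi13} G. Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations, \emph{Acta Math.} 210 (2013).
\bibitem{St23} B. Stufler, Local convergence of random planar graphs, \emph{J. Eur. Math. Soc.} 25 (2023).
\bibitem{St22} B. Stufler, The scaling limit of random cubic planar graphs, arXiv:2203.07306.
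\bibitem{St26} B. Stufler, Non-bijective scaling limits and phase transitions of planar maps, arXiv:2608.21063.
\bibitem{Ta} M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, \emph{Publ. Math. IH\'ES} 81 (1995).
\bibitem{Tu} W. T. Tutte, A census of planar maps, \emph{Canad. J. Math.} 15 (1963).
\end{thebibliography}

\end{document}
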